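\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\def\P{\mathbb P}
\def\E{\mathbb E}

\begin{document}
\title{Tracy--Widom laws of every order at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the particles of a $\beta$-ensemble near a soft edge at which the equilibrium density behaves like an arbitrary power, for any fixed $\beta>0$. We prove that they converge, in total variation and at a polynomial rate, to a point process which depends on the potential only through two numbers read at the edge. Away from the edge we assume only confinement and H\"older regularity. For real analytic potentials this gives universality at every endpoint of the support, with no convexity, one-cut or off-criticality assumption. The limit is a law $TW(\beta,k)$ determined by the order of vanishing $2k+\frac12$ of the density, and $TW(\beta,0)$ is the Tracy--Widom $\beta$ law. We characterize the limiting processes as Gibbs measures and compute their right tail. As an application, we show that the operator limit conjectured by Krishnapur, Rider and Vir\'ag for the singular edges fails for every $k\geq1$ and every $\beta>0$.
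\end{abstract}

\section{Introduction}

Much of what is known about extreme eigenvalues at a general inverse temperature $\beta>0$ goes back to the tridiagonal matrices of Dumitriu and Edelman \cite{DE}. They realize, for a quadratic potential $V$, the $\beta$-ensemble with density
\begin{equation}\label{ens}
\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,\exp\Big(-\frac{\beta N}2\sum_{i=1}^NV(\lambda_i)\Big).
\end{equation}
Ram\'irez, Rider and Vir\'ag \cite{RRV} used them to prove that the extreme particles converge to the spectrum of the stochastic Airy operator, and so defined the Tracy--Widom $\beta$ law. Allez and Dumaz \cite{AD} then showed that this law turns into the Gumbel law as $\beta\to0$, and Dumaz and Labb\'e \cite{DL} obtained the Poisson limit of the bottom of the spectrum.

These works describe how the law of the extreme particle depends on the temperature. The present paper is about its dependence on the potential: which laws appear at the edge of \eqref{ens} when $V$ is arbitrary?

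The answer is known for \emph{regular} potentials, whose equilibrium density is positive inside its support and vanishes like a square root at the endpoints. The Tracy--Widom $\beta$ law was obtained by Krishnapur, Rider and Vir\'ag \cite{KRV} for convex polynomials, by Bourgade, Erd\H os and Yau \cite{BEY} for one-cut $C^4$ potentials and $\beta\geq1$, and by transport methods in \cite{BFG,Be} for smoother potentials. See \cite{BH} for a recent approach through loop equations and \cite{Kw} for recent work on operator limits.

Already for polynomial $V$, however, the density can vanish to any order $2k+\frac12$. These multicritical edges were considered in physics by Bowick and Br\'ezin \cite{BB}. For $\beta=2$, Claeys and Vanlessen \cite{CV} proved universality when $k=1$, and Claeys, Its and Krasovsky \cite{CIK} studied the higher order Tracy--Widom distributions for all $k$. For general $\beta$, a limit was conjectured in \cite{KRV} in the form of an explicit random Schr\"odinger operator. To our knowledge, the existence of a limit has remained open. The local laws of \cite{BEY,BMP} exclude such edges, and the central limit theorem of \cite{BLS} covers them only for test functions satisfying additional constraints.

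We prove that the limit exists and is universal for every $\beta>0$. Theorem \ref{main} applies to an edge with any power-law behavior. The support may have several components, and the equilibrium measure may have other singular points. The convergence holds in total variation for polynomially many particles. In particular every endpoint of every real analytic potential is covered (Corollary \ref{analytic}). Theorem \ref{tail} gives the right tail of the new laws, and it follows that the operator proposed in \cite{KRV} is never the limit when $k\geq1$ (Theorem \ref{krv}). We describe the true limit as a Gibbs measure (Proposition \ref{gibbs}). We do not construct an operator for it.

The proof uses no matrix model. A rigidity estimate from potential theory, insensitive to singularities, locates the particles up to $\log^2N$ labels. Given the remaining particles, the first $K$ are then stochastically trapped between two explicit gases. One integration by parts shows that these two gases have almost the same mean counting function at an intermediate scale. Since they are ordered, they can be coupled closely at that scale, and resampling the particles below it gives closeness in total variation.

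Several ingredients are borrowed. Conditioning on distant particles is the starting point of \cite{BEY}, and monotone comparison at an edge is central in the work of Aggarwal and Huang \cite{AH}. The integration by parts is Johansson's loop equation \cite{Jo}. Our rigidity estimate combines the one-particle resampling bounds of Ameur \cite{Am1,Am2} with a discrepancy argument for simple zeros of polynomials in the manner of Erd\H os \cite{Er} and Blatt \cite{Bl}.

\medskip

The paper is organized as follows. Section \ref{review} recalls the facts we need on equilibrium measures and on the stochastic Airy operator. Section \ref{model} treats a model problem, the gas in an exact power-law background, and constructs the limit. In Section \ref{results} we state and prove the main results. Section \ref{appl} applies them to analytic potentials and to the conjecture of \cite{KRV}. Two proofs are deferred to the appendix.

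\section{Soft edges: A short review}\label{review}

For a compactly supported measure $\mu$ we write $U^\mu(z)=\int\log|z-t|\,d\mu(t)$. We set $x_\pm=\max(\pm x,0)$.

If $V$ is continuous and $\liminf_{|x|\to\infty}V(x)/\log|x|>2$, the functional $\int (V-U^\mu)\,d\mu$ has a unique minimizer $\mu_V$ among probability measures, and $\mu_V$ has compact support \cite[Chapter I]{ST}. Our global assumption is
\begin{itemize}
\item[(H)] $V:\R\to\R$ is locally H\"older continuous, $\liminf_{|x|\to\infty}V(x)/\log|x|>2$, and $\mu_V(I)\leq C|I|^\gamma$ for all intervals $I$ and some $C>0$, $\gamma\in(0,1]$.
\end{itemize}
Then $U^{\mu_V}$ is H\"older continuous. For a suitable constant $c_V$, the \emph{effective potential}
\[
\zeta_V:=\tfrac12V-U^{\mu_V}-c_V
\]
is nonnegative and vanishes on the support of $\mu_V$. These two properties characterize $\mu_V$.

We work with left edges, the case of right edges being symmetric. Given $\alpha,\kappa>0$, we call $E$ an \emph{edge of type $(\alpha,\kappa)$} if for some $a,\delta>0$
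\begin{equation}\label{edge}
\begin{aligned}
\mu_V([E,E+x])&=a\,x^\alpha+O(x^{\alpha+\delta}) &&\text{as }x\downarrow0,\\
\zeta_V(E+x)&=\kappa a\,x_-^\alpha+O(|x|^{\alpha+\delta})&&\text{as }x\to0 .
\end{aligned}
\end{equation}
Every type occurs, since one may choose $\mu$ and $\zeta$ first and put $V=2(U^\mu+\zeta)$.

Suppose that $V$ is real analytic and $V(x)/\log|x|\to\infty$. By \cite{DKM}, the support of $\mu_V$ is a finite union of intervals, and there is a real analytic function $q$ such that $\mu_V$ has density $\frac1\pi\sqrt{q_-}$ and $(\zeta_V')^2=q$ off the support. At an endpoint, $q$ vanishes to order $4k+1$ for some integer $k\geq0$ \cite{KM}. Hence (H) holds, and by integration every left endpoint is an edge of type
\begin{equation}\label{antype}
(\alpha,\kappa)=\big(2k+\tfrac32,\ \pi\big).
\end{equation}
We call $k$ its \emph{order}. All orders occur. Indeed, let $\frac12V_k'$ be the polynomial part at infinity of $c\,z^{2k}\sqrt{z(z-1)}$, where $c$ makes $\frac c\pi x^{2k}\sqrt{x(1-x)}$ a probability density on $[0,1]$. This is the equilibrium density of $V_k$, and $\zeta_{V_k}>0$ outside $[0,1]$.

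Finally, let $\Lambda_0^\beta<\Lambda_1^\beta<\cdots$ be the Dirichlet eigenvalues on $\R_+$ of the stochastic Airy operator $-\frac{d^2}{dt^2}+t+\frac2{\sqrt\beta}B'_t$, where $B'$ is a white noise. For $V(x)=x^2/2$ and $\lambda_1<\dots<\lambda_N$, Theorem 1.1 of \cite{RRV} states that $(N^{2/3}(\lambda_j+2))_{j\geq1}$ converges to $(\Lambda^\beta_{j-1})_{j\geq1}$ in finite dimensional distributions. The law of $-\Lambda_0^\beta$ is $TW(\beta)$. For an extreme edge of order $k$, the conjecture of \cite{KRV} is that the same holds, with a scale of order $N^{2/(4k+3)}$, for the operator
\begin{equation}\label{Sk}
\mathcal S_{\beta,k}=-\frac{d^2}{dt^2}+t^{\frac1{2k+1}}+\frac2{\sqrt\beta}\,t^{-\frac k{2k+1}}B'_t .
\end{equation}

\section{A log-gas in a power-law background}\label{model}

In this section $\beta,\alpha,\kappa>0$ are fixed, and the positive constants $c,C$ depend only on them. We write $d_m$ for the total variation distance between the laws of the first $\lfloor m\rfloor$ coordinates of two random sequences.

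\subsection{Definition}
For a function $W$ on an interval $I$, let $Q_W$ be the law on $\{x_1<\dots<x_K\}\subset I^K$ with density proportional to
\[
\prod_{i<j}(x_j-x_i)^\beta\exp\Big(-\beta\sum_{i=1}^KW(x_i)\Big).
\]
The counting function of a configuration is $\cN(t)=\#\{i:x_i\leq t\}$. Set
\[
n(t)=t_+^\alpha,\qquad\zeta_*(x)=\kappa\,x_-^\alpha,\qquad W_b(x)=\zeta_*(x)+\int_0^b\log|x-t|\,dn(t),
\]
and
\[
R=K^{1/\alpha},\qquad A=\log^3K,\qquad R_\pm=(K\pm A)^{1/\alpha}.
\]
We denote by $J_K$ the law $Q_{W_R}$ on $[-R,R)$. It describes $K$ charges in a background of total charge $K$. We denote by $J_K^\pm$ the laws $Q_{W_{R_\pm}}$ on $[-R,R_\pm)$, for which the background has charge $K\pm A$.

A continuous function $W$ on $[-R,b)$ is called \emph{admissible} if $R_-\leq b\leq R_+$ and
\begin{equation}\label{adm}
W-W_{R_+}\ \text{ and }\ W_{R_-}-W\ \text{ are nondecreasing,}
\end{equation}
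on $[-R,b)$ and on $[-R,R_-)$ respectively. For example, $W_R$ is admissible.

The density $p$ of $Q_W$ satisfies $p(x\vee y)p(x\wedge y)\geq p(x)p(y)$ on $\R^K$, whatever $W$ is, because $s\mapsto s_+^\beta$ is log-concave. So increasing functions are positively correlated under $Q_W$ \cite{KR}, and multiplying $p$ by a coordinatewise nonincreasing function makes the law stochastically smaller. For admissible $W$ this gives
\begin{equation}\label{order}
J_K^-\ \preceq\ Q_W\ \preceq\ J_K^+ .
\end{equation}
By Strassen's theorem \cite{Str}, these laws can be coupled so that the configurations are ordered coordinate by coordinate.

We shall also use an elementary fact. If two probability measures satisfy $d\mathsf G'/d\mathsf G\propto e^{\Psi}$, and $\Psi$ has oscillation at most $\eps$ on a set $\cR$, then conditioning both on $\cR$ shows that
\begin{equation}\label{tv}
d_{\rm TV}(\mathsf G,\mathsf G')\leq\eps+\mathsf G(\cR^c)+\mathsf G'(\cR^c).
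\end{equation}

\subsection{Rigidity}
The next estimate will be applied both to the model and to \eqref{ens}. It is proved in Appendix \ref{app}.

\begin{proposition}\label{rigid}
Let $\gamma\in(0,1]$ and $\Gamma\geq\max(N,3)$. Let $\mu$ be a positive measure of mass $N$ with support $S\subset[-\Gamma,\Gamma]$, such that $\mu(I)\leq\Gamma|I|^\gamma$ for all intervals with $|I|\leq1$. Let $\zeta:\R\to[0,\infty]$ be measurable with $\int(1+|x|)e^{-\beta\zeta(x)/2}dx\leq\Gamma$. Assume that each point of $S$ lies in a closed interval of length $1/\Gamma$ on which $\zeta\leq\log\Gamma$ almost everywhere.

Then for $N$ particles with law $Q_{U^\mu+\zeta}$, with probability at least $1-1/\Gamma$,
\[
\sup_t\big|\cN(t)-\mu((-\infty,t])\big|\leq C\log^2\Gamma\qquad\text{and}\qquad\max_i\zeta(x_i)\leq C\log\Gamma .
\]
The constant $C$ depends only on $\beta$ and $\gamma$.
\end{proposition}

The proposition applies to $J_K$ with $\gamma=\min(\alpha,1)$ and any $\Gamma\geq CK^C$, taking $\zeta=+\infty$ outside the interval.

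For $J_K^\pm$, take $\mu=\frac K{K\pm A}1_{[0,R_\pm]}\,dn$. Then $W_{R_\pm}-U^\mu-\zeta_*$ is bounded by $CA\log K$ on $[-R,R_\pm]$. After adding a constant to the potential, the proposition applies with $\Gamma=\exp(C\log^4K)$. So for large $K$, with $J_K^\pm$-probability at least $1-\exp(-\log^4K)$,
\begin{equation}\label{rigpm}
\sup_t|\cN(t)-n(t\wedge R_\pm)|\leq\log^9K,\qquad x_1\geq-(\log K)^{5/\alpha}.
\end{equation}

\subsection{Loss of memory of the boundary}

\begin{theorem}\label{memory}
For all large $K$ and all admissible $W$, we have $d_{K^{1/3}}(Q_W,J_K)\leq CK^{-c}$.
\end{theorem}

We work at the intermediate scale $r=\sqrt R$. Write $\E^\pm$ for the expectation under $J_K^\pm$. The following lemma is proved at the end of this subsection.

\begin{lemma}\label{mean}
There is $c_1\in(0,1)$ such that, for large $K$,
\[
\int_0^\infty\big(\E^-[\cN(t)]-\E^+[\cN(t)]\big)\,\frac{r\,dt}{(r+t)^2}\leq K^{-c_1}.
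\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{memory}]
Since $W_R$ is admissible, it suffices to compare $Q_W$ with $J_K^-$. Couple $x\sim Q_W$ and $x'\sim J_K^-$ so that $x_i'\leq x_i$ for all $i$. The difference of the counting functions, $D=\cN'-\cN$, takes nonnegative integer values. By \eqref{order} and Lemma \ref{mean},
\begin{equation}\label{Dsmall}
\E\int_0^\infty D(t)\,\frac{r\,dt}{(r+t)^2}\leq K^{-c_1}.
\end{equation}

\emph{Step 1: choice of a cut point.} For $v\in[r,2r]$ let
\[
\mathcal I(v)=\int_{v+K^{-2}}^\infty D(t)\,\frac{v+r}{(t-v)(t+r)}\,dt .
\]
Treating $t\leq4r$ and $t>4r$ separately, we find
\[
\frac1r\int_r^{2r}1_{\{t>v+K^{-2}\}}\frac{v+r}{(t-v)(t+r)}\,dv\leq C\log K\,\frac r{(r+t)^2}.
\]
Now average over $v\in[r,2r]$. By \eqref{Dsmall}, the average of $\E[\mathcal I(v)]$ is at most $CK^{-c_1}\log K$, and that of $\E[D(v)]$ is at most $9K^{-c_1}$. The average number of points of $x$ and $x'$ in $(v,v+K^{-2}]$ is at most $2/K$. By Markov's inequality there is a deterministic $v\in[r,2r]$ such that the event
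\[
\mathcal C=\big\{D=0\text{ on }[v,v+K^{-2}],\quad\mathcal I(v)\leq K^{-c_1/2}\big\}
\]
has probability at least $1-CK^{-c}$.

\emph{Step 2: resampling below the cut.} Let $y$ and $y'$ be the parts of $x$ and $x'$ in $(v,\infty)$. Let $\mathsf G_y$ be the conditional law under $Q_W$ of the points in $[-R,v]$ given $y$, and define $\mathsf G'_{y'}$ in the same way from $J_K^-$. The laws of the two configurations in $[-R,v]$ are $\E[\mathsf G_y]$ and $\E[\mathsf G'_{y'}]$. Their distance is therefore at most $\E[d_{\rm TV}(\mathsf G_y,\mathsf G'_{y'})]$.

On $\mathcal C$, the families $y$ and $y'$ have the same size. So $\mathsf G_y$ and $\mathsf G'_{y'}$ describe the same number $m$ of points $u_1<\dots<u_m$, and
\[
\frac{d\mathsf G'_{y'}}{d\mathsf G_y}\propto\exp\Big(-\beta\sum_i\Phi(u_i)\Big),\qquad
\Phi(s)=W_{R_-}(s)-W(s)+\sum_j\log\frac{y_j-s}{y_j'-s}.
\]
The last sum has derivative $\int_v^\infty D(t)(t-s)^{-2}dt\geq0$, and its increment on $[-r,v]$ is $\mathcal I(v)$. By \eqref{adm}, the function $W_{R_-}-W$ is nondecreasing, and its increment on $[-r,v]$ is at most that of $W_{R_-}-W_{R_+}$, hence at most $CAr/R$. Thus $\Phi$ is nondecreasing and
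\[
\Phi(v)-\Phi(-r)\leq K^{-c_1/2}+CAr/R .
\]

Let $\cR$ be the set of configurations with no point below $-r$ and with $|\cN-n|\leq\log^9K$ on $[-r,v]$. On $\cR$,
\[
\sum_i\Phi(u_i)=m\Phi(v)-\int_{-r}^vn\,d\Phi-\int_{-r}^v(\cN-n)\,d\Phi .
\]
Only the last term depends on $u$, and it is at most $CK^{-c}$ in absolute value. Moreover \eqref{order} and \eqref{rigpm} give $\E[\mathsf G_y(\cR^c)+\mathsf G'_{y'}(\cR^c)]\leq1/K$. By \eqref{tv}, the laws of the two configurations in $[-R,v]$ are at distance at most $CK^{-c}$. On $\cR$ they contain at least $n(r)-\log^9K\geq K^{1/3}$ points, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mean}]
Under $J_K^\pm$, put $X=\sum_i\delta_{x_i}$, $\mu=1_{[0,R_\pm]}dn$ and $\nu=X-\mu$. Let $H(t)=\nu((-\infty,t])$. Since $|H|\leq2K$ always, \eqref{rigpm} gives $\E^\pm[\|H\|_\infty^2]\leq2\log^{18}K$.

\emph{Step 1: the loop equation.} Let $\varphi\in C_c^\infty((0,R_-))$ and set
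\[
f=\frac{\varphi}{n'},\qquad g(x)={\rm p.v.}\!\int\frac{\varphi(t)}{t-x}\,dt,\qquad f^{[1]}(x,t)=\frac{f(x)-f(t)}{x-t}.
\]
On the support of $f$, the potential $W=W_{R_\pm}$ is smooth and $W'(x)={\rm p.v.}\int\frac{d\mu(t)}{x-t}$. Integrating by parts in each variable gives
\[
\E^\pm\Big[\Big(1-\frac\beta2\Big)X(f')+\frac\beta2\,X^{\otimes2}(f^{[1]})-\beta X(fW')\Big]=0 .
\]
We have $\int f^{[1]}(x,t)\,d\mu(t)=f(x)W'(x)+g(x)$ for all $x$, and $\mu^{\otimes2}(f^{[1]})=2\mu(fW')$ by symmetry. Substituting $X=\mu+\nu$, we obtain
\begin{equation}\label{loop}
\beta\,\E^\pm[\nu(g)]=\Big(\frac\beta2-1\Big)\Big(\int f'dn+\E^\pm[\nu(f')]\Big)-\frac\beta2\,\E^\pm\big[\nu^{\otimes2}(f^{[1]})\big].
\end{equation}
The term $\int f'dn$ is the same for both signs.

\emph{Step 2: one scale.} Suppose that $\varphi$ is supported in $[\ell/2,2\ell]$ and $\|\varphi(\ell\,\cdot)\|_{C^3}\leq1$. Then
\[
\|g'\|_{L^1}\leq C,\qquad\|f'\|_{L^1}+\|\partial_x\partial_tf^{[1]}\|_{L^1(\R^2)}\leq C\ell^{-\alpha}.
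\]
By scaling it is enough to check this for $\ell=1$. In that case $g'$ is bounded and is $O(x^{-2})$ at infinity. The mixed derivative is bounded, vanishes unless $x$ or $t$ lies in $[1/2,2]$, and is $O(|x-t|^{-2})$ at infinity.

Now write $\nu(g)=-\int Hg'$, and similarly for $\nu(f')$ and $\nu^{\otimes2}(f^{[1]})$. Using \eqref{loop} when $1\leq\ell\leq R/8$, and the bound on $\|g'\|_{L^1}$ otherwise, we get
\begin{equation}\label{onescale}
\big|\E^-[\nu(g)]-\E^+[\nu(g)]\big|\leq C\log^{18}K\times
\begin{cases}\ell^{-\alpha}&\text{if }1\leq\ell\leq R/8,\\ 1&\text{for any }\ell>0.\end{cases}
\end{equation}

\emph{Step 3: summing the scales.} Take $\varphi(t)=\frac{\sqrt{rt}}{\pi(r+t)}$ for $t>0$. Its Stieltjes transform is $\int_0^\infty\frac{\varphi(t)}{t-z}dt=\frac{\sqrt r}{\sqrt r+\sqrt{-z}}$, so
\[
g(x)=\frac r{r+x}\quad(x\geq0),\qquad g(x)=\frac{\sqrt r}{\sqrt r+\sqrt{|x|}}\quad(x<0).
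\]
Cut $\varphi$ with a smooth dyadic partition of unity. The piece at scale $\ell\in2^{\mathbb Z}$ has rescaled $C^3$ norm at most $C\min(\ell/r,r/\ell)^{1/2}$. Summing \eqref{onescale} over $\ell$ gives
\[
\big|\E^-[\nu(g)]-\E^+[\nu(g)]\big|\leq C\log^{19}K\,\Big(r^{-\min(\alpha,1/2)}+\sqrt{r/R}\Big)\leq CK^{-c}.
\]
The two values of $\mu(g)$ differ by at most $2Ar/R_-$. Finally let $\hat g(x)=r/(r+x_+)$. Since $|g(x)-\hat g(x)|\leq\min(1,\sqrt{x_-/r})$, the bounds \eqref{rigpm} give $\E^\pm|X(g-\hat g)|\leq CK^{-c}$. Hence $\E^-[X(\hat g)]-\E^+[X(\hat g)]\leq CK^{-c}$. This is the claim, because $X(\hat g)=\int_0^\infty\cN(t)\,r(r+t)^{-2}dt$.
\end{proof}

\subsection{The limiting point process}
A rigid configuration of exterior charges creates an admissible potential.

\begin{lemma}\label{exterior}
Let $K$ be large. Let $F$ be the distribution function of a compactly supported positive measure, with $F=n$ on $(-\infty,2R]$. Let $y_1<y_2<\cdots$ be a finite family whose counting function $\cN_y$ satisfies
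\begin{equation}\label{good}
(F-K-A)_+\leq\cN_y\leq(F-K+A)_+\quad\text{on }\R .
\end{equation}
Then $W(x)=\zeta_*(x)+\int\log|x-t|\,dF(t)-\sum_j\log(y_j-x)$ is admissible on $[-R,y_1)$.
\end{lemma}

\begin{proof}
Condition \eqref{good} forces $R_-\leq y_1\leq R_+$. For $x<\min(y_1,R_\pm)$, an integration by parts gives
\begin{equation}\label{force}
(W-W_{R_\pm})'(x)=\int\frac{\cN_y(t)-(F(t)-K\mp A)_+}{(t-x)^2}\,dt ,
\end{equation}
which has the sign required in \eqref{adm}.
\end{proof}

\begin{theorem}\label{limit}
There is a law $\mathsf E_{\beta,\alpha,\kappa}$ on increasing sequences $x_1<x_2<\cdots$ such that
\[
d_{K^{1/3}}(J_K,\mathsf E_{\beta,\alpha,\kappa})\leq CK^{-c}.
\]
The same bound holds for $d_{K^{1/3}}(J_K,J_{K'})$ whenever $K'\geq K^2$.
\end{theorem}

\begin{proof}
We may assume that $K$ is large. First let $K^2\leq K'\leq K^4$ and $F=\min(n,K')$. Apply Proposition \ref{rigid} to $J_{K'}$ with $\Gamma=K^C$. With probability at least $1-1/K$ we have $x_1\geq-R$ and $|\cN-F|\leq A$, and the latter implies \eqref{good} for $y=(x_j)_{j>K}$. Given such a $y$ and the event $\{x_1\geq-R\}$, the first $K$ points have the law $Q_W$ with $W$ as in Lemma \ref{exterior}. Theorem \ref{memory} gives $d_{K^{1/3}}(J_K,J_{K'})\leq CK^{-c}$.

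Chaining this bound along $K,K^2,K^4,\dots$ extends it to all $K'\geq K^2$, because $\sum_jK^{-c2^j}\leq CK^{-c}$. So each finite dimensional marginal of $(J_K)$ is a Cauchy sequence in total variation. The limits are consistent and define $\mathsf E_{\beta,\alpha,\kappa}$.
\end{proof}

\section{Statistics of $\beta$-ensembles at a soft edge}\label{results}

\subsection{The particles closest to the edge}
Let $E$ be an edge of type $(\alpha,\kappa)$, with $a$ as in \eqref{edge}. Fix $E_0<E$ such that $\zeta_V>0$ on $[E_0,E)$. Let $\lambda_{(1)}<\lambda_{(2)}<\cdots$ be the particles of \eqref{ens} to the right of $E_0$, and set
\[
x_j^N=(aN)^{1/\alpha}\,(\lambda_{(j)}-E),
\]
with $x_j^N=+\infty$ if there are fewer than $j$ of them. Our main result is the following.

\begin{theorem}\label{main}
Let $\beta>0$, let $V$ satisfy {\rm(H)}, and let $E$ be an edge of type $(\alpha,\kappa)$. There are $c,C>0$ such that, for all large $N$,
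\[
d_{N^c}\big((x_j^N)_{j\geq1},\ \mathsf E_{\beta,\alpha,\kappa}\big)\leq CN^{-c}.
\]
\end{theorem}

The next result gives the right tail of $-x_1$. For the Tracy--Widom $\beta$ law the leading term is in \cite{RRV}; see \cite{DV,Ba} for finer estimates at a regular edge.

\begin{theorem}\label{tail}
Under $\mathsf E_{\beta,\alpha,\kappa}$, as $s\to+\infty$,
\[
\log\P[x_1\leq-s]=-\beta\kappa\,s^\alpha+O(\log^3s).
\]
\end{theorem}

The limit also has an intrinsic description, proved in Appendix \ref{app}. Put $\mathsf k(x,t)=\log\frac{|x-t|}{1+|t|}$.

\begin{proposition}\label{gibbs}
$\mathsf E_{\beta,\alpha,\kappa}$ is the only law on increasing sequences with the following two properties.
\begin{itemize}
\item[(i)] Almost surely, $\cN(t)=t^\alpha+O(\log^2t)$ as $t\to+\infty$.
\item[(ii)] For each $m\geq1$, the law of $(x_1,\dots,x_m)$ given $(x_j)_{j>m}$ is $Q_W$ on $(-\infty,x_{m+1})$, where
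\[
W(x)=\zeta_*(x)+\lim_{T\to\infty}\Big(\int_0^T\mathsf k(x,t)\,dn(t)-\sum_{j>m,\ x_j\leq T}\mathsf k(x,x_j)\Big).
\]
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{main}}
Constants may now depend on $V$, $E$ and $E_0$. Put $L=(aN)^{1/\alpha}$ and $L_0=L(E-E_0)$, and use the coordinate $x=L(\lambda-E)$. Let $\mu$ be the image of $N\mu_V$, and let $\zeta(x)=N\zeta_V(E+x/L)$. The rescaled particles have law $Q_{U^\mu+\zeta}$. Let $\nu$ be their counting measure minus $\mu$.

The function $\zeta_V$ is locally H\"older, vanishes on the support, and is at least $c\log|\lambda|$ near infinity. So Proposition \ref{rigid} applies with $\Gamma=N^C$. Also $\zeta(x)\geq c|x|^\alpha$ on $[-L_0,0]$. Hence, with probability at least $1-1/N$,
\begin{equation}\label{rigN}
\sup_t|\nu((-\infty,t])|\leq C\log^2N,\qquad x_1^N\geq-C(\log N)^{1/\alpha}.
\end{equation}

Take $K=\lfloor N^{c_0}\rfloor$, with $c_0>0$ small and chosen below. Let $R$ and $A$ be as in Section \ref{model}. By \eqref{edge},
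\begin{equation}\label{close}
\sup_{0\leq t\leq2R}|\mu([0,t])-n(t)|+\sup_{|x|\leq2R}|\zeta(x)-\zeta_*(x)|\leq\eps:=CR^{\alpha+\delta}L^{-\delta}.
\end{equation}
Let $F$ be the distribution function of $1_{[0,2R]}dn+1_{(2R,\infty)}d\mu$.

We condition on the particles to the left of $-L_0$, on $y=(x_j^N)_{j>K}$, and on the event $\{x_1^N\geq-R\}$. Since $A\gg\log^2N$, the bounds \eqref{rigN} show that, up to an event of probability $1/N$, the last event occurs, $y$ satisfies \eqref{good}, and $|\nu((-\infty,t])|\leq C\log^2N$ for all $t\leq-L_0$.

The measure $\mu$ has no mass in $[-L_0,0)$. The conditional law of $(x_1^N,\dots,x_K^N)$ is therefore $Q_{W+e}$ on $[-R,y_1)$, where $W$ is the admissible potential of Lemma \ref{exterior} and
\[
e(x)=(\zeta-\zeta_*)(x)+\int_0^{2R}\log|x-t|\,(d\mu-dn)(t)-\int_{-\infty}^{-L_0}\log(x-t)\,d\nu(t).
\]

We bound the oscillation of $e$ on $[-R,2R]$. The first term is at most $\eps$ in absolute value. In the second term, replace $\log|x-t|$ by $\log\max(|x-t|,N^{-C'})$. By the H\"older bounds on $\mu$ and $n$, this changes the integral by at most $1/N$ if $C'$ is large. The new integrand has supremum and total variation $O(\log N)$, so by \eqref{close} its integral is $O(\eps\log N)$. The third term has derivative $O(L_0^{-1}\log^2N)$, by an integration by parts. Thus
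\[
\operatorname{osc}e\leq C\big(\eps\log N+N^{-1}+RL^{-1}\log^2N\big)\leq K^{-2}
\]
for large $N$, provided that $c_0$ is small enough.

By \eqref{tv}, $d_{\rm TV}(Q_{W+e},Q_W)\leq\beta/K$. Theorems \ref{memory} and \ref{limit} give $d_{K^{1/3}}(Q_W,\mathsf E_{\beta,\alpha,\kappa})\leq CK^{-c}$. Averaging over the conditioning finishes the proof.\qed

\subsection{Proof of Theorem \ref{tail}}
We prove both bounds under $J_K$, uniformly in large $K$, and then let $K\to\infty$. This requires a form of rigidity with no loss in $K$.

\begin{lemma}\label{uniform}
Let $h(t)=\cN(t)-n(t\wedge R)$ and $\Xi=\sup_t|h(t)|/\log^2(2+t_+)$. The expectation of $\Xi$ under $J_K$ is bounded uniformly in $K$.
\end{lemma}

\begin{proof}
Define $t_j>0$ by $n(t_j)=\frac12\,2^{j/3}$. Let $\mathcal E_j$ be the event that $|h|\leq C_*j^2$ on $(-\infty,t_j]$, where $C_*$ is a large constant.

If $K\leq4^j$, Proposition \ref{rigid} with $\Gamma=2^{Cj}$ gives $J_K(\mathcal E_j^c)\leq2^{-j}$. If $K>4^j$ and $j$ is large, $\mathcal E_j$ depends only on the first $\lfloor2^{j/3}\rfloor$ points. Comparing with $J_{2^j}$ through Theorem \ref{limit} gives $J_K(\mathcal E_j^c)\leq C2^{-cj}$.

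When $\mathcal E_i$ holds for all $i\geq j$, we have $\Xi\leq Cj^2$. Hence $J_K(\Xi>Cj^2)\leq C2^{-cj}$ for all $j$ and $K$.
\end{proof}

\emph{Upper bound.} Let $\varrho$ be the one-point function of $J_K$. On $[-R,R)$ we have $\varrho=e^{\phi-\beta\zeta_*}$, where
\[
\phi(z)=\log\int\prod_{j=1}^{K-1}|z-u_j|^\beta\,d\sigma(u)-\beta\int_0^R\log|z-t|\,dn(t)
\]
and $\sigma$ is a finite positive measure with a bounded density on $[-R,R]^{K-1}$. The function $\phi$ is continuous on $\C$, subharmonic off $[0,R]$, and tends to $-\infty$ at infinity. For $2\leq s\leq R$ this gives $\phi(-s)\leq\int_0^R\omega\log\varrho$, where
\[
\omega(t)=\frac{\sqrt{s(R+s)}}{\pi(t+s)\sqrt{t(R-t)}}
\]
is the density of the harmonic measure of $[0,R]$ seen from $-s$.

We have $\omega(t)\leq\frac{C\sqrt s}{(t+s)\sqrt t}$ for $t\leq R/2$, and $\omega(t)\leq\frac{C\sqrt s}{R\sqrt{R-t}}$ for $t>R/2$. It follows that $\int\omega\log\omega\leq C$ and $\int\omega(t)\log(1+t)\,dt\leq C\log s$. Let $w(t)=(1+t)^{-\alpha-1}$. Lemma \ref{uniform} shows that $\int_0^R\varrho w\leq C$. By Jensen's inequality,
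\[
\phi(-s)\leq\log\int_0^R\varrho w+\int_0^R\omega\log\frac\omega w\leq C\log s .
\]
So $\varrho(-s)\leq s^Ce^{-\beta\kappa s^\alpha}$. Integrating, we get $J_K(x_1\leq-s)\leq s^Ce^{-\beta\kappa s^\alpha}$ for $s\geq2$, with a new $C$.

\medskip
\emph{Lower bound.} Let $h_1(t)=(\cN(t)-1)_+-n(t\wedge R)$, which depends only on $x_2,\dots,x_K$. By Lemma \ref{uniform} and the upper bound, there is $T\geq2$, independent of $K$, such that with probability at least $1/2$
\[
|x_2|\leq T\qquad\text{and}\qquad|h_1(t)|\leq T\log^2(2+t_+)\ \text{ for all }t.
\]
Condition on such $x_2,\dots,x_K$. The density of $x_1$ on $[-R,x_2)$ is proportional to $e^{\beta(u-\zeta_*)}$, where $u(x)=\int\log|x-t|\,dh_1(t)$.

For $x\leq-2T$ we have $|u'(x)|=|\int h_1(t)(t-x)^{-2}dt|\leq C|x|^{-1}\log^2|x|$, and so
\[
|u(x)-u(-2T)|\leq C\log^3|x|.
\]
For $-2T\leq x<x_2$ we have $u(x)-u(-2T)\leq C$. Indeed, the particles below $2T$ give a nonpositive contribution, the background on $[0,2T]$ gives a bounded one, and the part $t>2T$ of the integral has a bounded derivative.

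The normalizing constant is thus at most $Ce^{\beta u(-2T)}$. For $2T\leq s\leq R-1$, integrating the density over $[-s-s^{-\alpha},-s]$ gives
\[
J_K(x_1\leq-s)\geq\exp(-\beta\kappa s^\alpha-C\log^3s).
\]
This completes the proof.\qed

\section{Applications to random matrix theory}\label{appl}

\subsection{Higher order Tracy--Widom $\beta$ laws}
Let $\alpha_k=2k+\frac32$. We define $TW(\beta,k)$ as the law of $-(\pi\alpha_k)^{1/\alpha_k}x_1$ under $\mathsf E_{\beta,\alpha_k,\pi}$.

\begin{corollary}\label{analytic}
Let $\beta>0$, and let $V$ be real analytic with $V(x)/\log|x|\to\infty$. Let $E$ be the left endpoint of any component of the support of $\mu_V$, and let $k$ be its order. Then $(x_j^N)$ converges to $\mathsf E_{\beta,\alpha_k,\pi}$ as in Theorem \ref{main}. In particular,
\[
(\pi\alpha_k\,aN)^{\frac2{4k+3}}\,\big(E-\lambda_{(1)}\big)\longrightarrow TW(\beta,k)
\]
in total variation. Moreover $TW(\beta,0)=TW(\beta)$, and
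\begin{equation}\label{twtail}
\P[TW(\beta,k)\geq s]=\exp\Big(-\frac{2\beta}{4k+3}\,s^{2k+\frac32}+O(\log^3s)\Big).
\end{equation}
\end{corollary}

\begin{proof}
Combine \eqref{antype} with Theorems \ref{main} and \ref{tail}. For $V(x)=x^2/2$ and $E=-2$ we have $a=2/(3\pi)$. By the theorem of \cite{RRV}, $\mathsf E_{\beta,3/2,\pi}$ is therefore the law of $(\frac2{3\pi})^{2/3}(\Lambda^\beta_{j-1})_{j\geq1}$.
\end{proof}

At a square-root edge, analyticity can be replaced by a mild local condition.

\begin{corollary}
Assume {\rm(H)}. Suppose that $V$ is $C^2$ near $E$, that $\mu_V$ has no mass in a left neighborhood of $E$, and that $\mu_V([E,E+x])=ax^{3/2}+O(x^{3/2+\delta})$ for some $a,\delta>0$. Then $(x_j^N)$ converges, as in Theorem \ref{main}, to $(\frac2{3\pi})^{2/3}$ times the spectrum of the stochastic Airy operator.
\end{corollary}

\begin{proof}
We check that $E$ has type $(\frac32,\pi)$. Take $E=0$ and $\delta<\frac12$. Write $\mu_V=\mu_0+\sigma$, where $\mu_0=a1_{[0,1]}\,d(t^{3/2})$. By direct computation, $U^{\mu_0}(x)+\pi a\,x_-^{3/2}$ is smooth near $0$.

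The $\sigma$-mass between $0$ and $t$ is $O(|t|^{3/2+\delta})$. Up to an affine function of $x$, $U^\sigma(x)$ is the $\sigma$-integral of $\log|1-x/t|+x/t$. On $|t|>2|x|$ this integrand is $O(x^2/t^2)$ with $t$-derivative $O(x^2/|t|^3)$, so an integration by parts gives $O(|x|^{3/2+\delta})$. On $|t|\leq2|x|$, truncate $\log|x-t|$ at scale $|x|^C$ using (H), and integrate by parts. This gives $O(|x|^{3/2+\delta}\log\frac1{|x|})$.

Hence $\zeta_V(x)=bx+\pi a\,x_-^{3/2}+O(|x|^{3/2+\delta/2})$ for some $b$. Since $\zeta_V$ vanishes along a sequence decreasing to $0$, we have $b=0$.
\end{proof}

\subsection{Breakdown of the conjectured operator limit}
As in the analysis of \cite{AD,DL}, a very low eigenvalue of \eqref{Sk} can be produced by a fluctuation of the noise on a short interval. For $k\geq1$ this mechanism is far too cheap to be compatible with \eqref{twtail}.

\begin{theorem}\label{krv}
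Let $\beta>0$ and $k\geq1$, and let $V$ and $E$ be as in Corollary \ref{analytic}, with $E$ of order $k$. There are no constants $a_N>0$ and $b_N$ such that $a_N(\lambda_{(1)}-b_N)$ converges in law to the lowest eigenvalue of $\mathcal S_{\beta,k}$.
\end{theorem}

For the polynomial $V_k$ of Section \ref{review}, Proposition \ref{rigid} shows that $\lambda_{(1)}$ is the smallest particle with probability tending to $1$. So the conjecture of \cite{KRV} fails for every $k\geq1$.

\begin{proof}
Let $\Lambda$ be the lowest eigenvalue. Take $f\in C_c^\infty((1,2))$ with $\|f\|_2=1$, and put $f_s(t)=s^{1/4}f(\sqrt s\,t)$ for $s\geq1$. Then $\Lambda\leq\langle f_s,\mathcal S_{\beta,k}f_s\rangle$. The right side is Gaussian, with mean at most $Cs$ and variance
\[
\frac4\beta\int t^{-\frac{2k}{2k+1}}f_s(t)^4\,dt=c\,s^{\frac12+\frac k{2k+1}}.
\]
Therefore
\[
\P[\Lambda\leq-s]\geq\exp\big(-Cs^{\frac32-\frac k{2k+1}}\big).
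\]
In particular $\Lambda$ is not constant. If the convergence held, Corollary \ref{analytic} and the convergence of types theorem would make $-\Lambda$ an increasing affine image of $TW(\beta,k)$. This contradicts \eqref{twtail}, because $\frac32-\frac k{2k+1}<2k+\frac32$.
\end{proof}

We leave open whether $\mathsf E_{\beta,\alpha_k,\pi}$ is the spectrum of another natural random operator when $k\geq1$.

\appendix
\section{Proofs of auxiliary results}\label{app}

\begin{proof}[Proof of Proposition \ref{rigid}]
We label the particles exchangeably and write $U=U^\mu$. We have
\[
\big|\log|z-t|-\log|z'-t|\big|\leq C|z-z'|^{\gamma/2}\big(|z-t|^{-\gamma/2}+|z'-t|^{-\gamma/2}\big)
\]
and $\int|z-t|^{-\gamma/2}d\mu(t)\leq C\Gamma$. So $U$ is continuous on $\C$, and $|U(z)-U(z')|\leq1$ whenever $|z-z'|\leq\eta_0:=\Gamma^{-C_0}$, for a large constant $C_0$.

\emph{Step 1: the potential seen by one particle.} Set
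\[
p_i(z)=\prod_{j\neq i}(z-x_j),\qquad u_i=\log|p_i|-U,\qquad M_i=\max_Su_i .
\]
The function $u_i$ is subharmonic off $S$ and tends to $-\infty$ at infinity. Hence $u_i\leq M_i$ on $\C$. For any $z_0$, Cauchy's estimate then gives $|p_i'(z)|\leq2\eta_0^{-1}e^{M_i+U(z_0)+1}$ when $|z-z_0|\leq\eta_0/2$. Consequently, for $T\geq0$,
\begin{equation}\label{persist}
u_i(z_0)\geq M_i-T\quad\Longrightarrow\quad u_i(z)\geq M_i-T-2\ \text{ for }|z-z_0|\leq\tfrac1{12}\eta_0e^{-T},
\end{equation}
because $|p_i(z)|\geq\frac12|p_i(z_0)|$ on this disc.

\emph{Step 2: each particle nearly maximizes its potential.} Given the other particles, $x_i$ has density $e^{\beta(u_i-\zeta)}/Z_i$. Apply \eqref{persist} with $T=0$ at a point of $S$ where $u_i=M_i$. The assumption on $\zeta$ near $S$ gives $Z_i\geq\Gamma^{-C}e^{\beta M_i}$. So the conditional density is at most
\[
\Gamma^C\,e^{\beta(u_i(x)-M_i)}\,e^{-\beta\zeta(x)} .
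\]
Take $T=C_1\log\Gamma$ with $C_1$ large. By the integrability assumption and a union bound, with probability at least $1-1/\Gamma$ we have
\begin{equation}\label{fekete}
u_i(x_i)\geq M_i-T,\qquad\zeta(x_i)\leq T,\qquad|x_i|\leq e^T\qquad\text{for all }i.
\end{equation}
This contains the second claim. The rest of the proof is deterministic and assumes \eqref{fekete}.

\emph{Step 3: the total potential is $O(\log\Gamma)$.} Let $\nu=\sum_i\delta_{x_i}-\mu$, $u=U^\nu$ and $M=\max_Su$. Since $\nu$ has mass zero, $u$ is harmonic at infinity with $u(\infty)=0$. It is subharmonic off $S$, so $u\leq M$ everywhere and $M\geq0$.

We have $u(z)=u_i(z)+\log|z-x_i|$, and so $M_i\geq M-\log(\Gamma+e^T)$. Put $\eta_1=\eta_0e^{-T}/12$. By \eqref{persist} and \eqref{fekete},
\begin{equation}\label{lower}
u\geq M-C\log\Gamma
\end{equation}
on each circle $|z-x_i|=\eta_1$. On the Riemann sphere minus the corresponding discs, $u$ is superharmonic, so \eqref{lower} holds there as well. At infinity it gives $M\leq C\log\Gamma$. We conclude that
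\[
|u(z)|\leq C\log\Gamma\qquad\text{for }\operatorname{Im}z>\eta_1 .
\]

\emph{Step 4: counting.} Put $\eta=2\eta_1$. Since $u$ is harmonic in the upper half-plane, $|\partial_xu(x+iy)|\leq Cy^{-1}\log\Gamma$ for $y\geq\eta$. Also
\[
\partial_xu(x+iy)=\int\frac{x-t}{(x-t)^2+y^2}\,d\nu(t).
\]
The kernel is $y^{-2}$-Lipschitz in $t$ and $\nu$ has mass zero, so this is at most $2N(\Gamma+e^T)y^{-2}$ in absolute value. Integrating the smaller of the two bounds over $y\geq\eta$ gives, for every $x$,
\[
\Big|\int\arctan\frac{x-t}\eta\,d\nu(t)\Big|\leq C\log^2\Gamma .
\]
The function $\frac12+\frac1\pi\arctan\frac{x-t}\eta$ lies between $1_{\{t\leq x-\sqrt\eta\}}-\sqrt\eta$ and $1_{\{t\leq x+\sqrt\eta\}}+\sqrt\eta$. For $C_0$ large, $N\sqrt\eta\leq1$, and every interval of length $2\sqrt\eta$ has $\mu$-mass at most $1$. The first claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gibbs}]
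For $x$ in a bounded set, $\mathsf k(x,t)=O(1/t)$ and $\partial_t\mathsf k(x,t)=O(1/t^2)$ as $t\to+\infty$. Under (i), an integration by parts shows that the limit defining $W$ exists locally uniformly. It also gives $W(x)=\zeta_*(x)+O(\log^3|x|)$ as $x\to-\infty$, so $Q_W$ is well defined.

\emph{Existence.} Lemma \ref{uniform} and Theorem \ref{limit} imply that, for each $T$, the law of the points in $(-\infty,T]$ under $J_K$ converges in total variation as $K\to\infty$. The bound of Lemma \ref{uniform} passes to the limit and gives (i).

Fix $m$ and $s$, and consider the event $\{-s\leq x_1,\ x_{m+1}\leq s\}$. Under $J_K$ restricted to this event, with $K$ large, resampling the first $m$ points in $[-s,x_{m+1})$ according to their conditional potential leaves the measure invariant. Up to an additive constant, this potential differs from the expression in (ii) stopped at $T$ by $O(\Xi\,T^{-1}\log^2T)$, uniformly in $K$. The resampling with the stopped potential involves only the points in $(-\infty,T]$. Using \eqref{tv}, we let $K\to\infty$ and then $T\to\infty$, and obtain the same invariance for $\mathsf E_{\beta,\alpha,\kappa}$ with the potential $W$. Letting $s\to\infty$ gives (ii).

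\emph{Uniqueness.} Let a law $P$ satisfy (i) and (ii). With probability tending to $1$ as $K\to\infty$,
\[
x_1\geq-R,\qquad|\cN-n|\leq A/2\ \text{ on }(-\infty,R^2],\qquad|\cN(t)-n(t)|\leq\log^3t\ \text{ for }t\geq R^2.
\]
Then $R_-\leq x_{K+1}\leq R_+$. Formula \eqref{force} holds for the potential in (ii) with $m=K$, $F=n$ and $y=(x_j)_{j>K}$. Its numerator has the required sign for $t\leq R^2$, and has absolute value at least $A/2$ on $[2R,3R]$. For $x\geq-R$, this interval contributes at least $A/(32R)$ in absolute value, while $t>R^2$ contributes $O(A/R^2)$.

So $W$ is admissible on $[-R,x_{K+1})$. Conditioning on $y$ and on $\{x_1\geq-R\}$, Theorem \ref{memory} gives $d_{K^{1/3}}(P,J_K)\to0$. Hence $P=\mathsf E_{\beta,\alpha,\kappa}$.
\end{proof}

\end{document}
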